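# Curvature flows of clusters with Plateau singularities: well-posedness and stability of multi-bubbles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove short-time existence and geometric uniqueness for mean curvature flow and surface diffusion of clusters with simplicial junctions of every order, in every dimension $d\ge3$. This includes the tetrahedral points of foams in $\mathbb R^3$. We then show that locally minimizing clusters are dynamically stable under surface diffusion, and that every standard $k$-bubble in $\mathbb R^d$, $k\le d+1$, is exponentially stable.

## 1. Introduction

By Plateau's laws, the films of a bubble cluster in $\mathbb R^3$ meet in threes along curves, and these curves meet in fours at tetrahedral points [T]. Tetrahedral points already occur in the standard triple bubble. The theory of strong solutions of curvature flows has so far excluded them.

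**Previous results.**

- For mean curvature flow with triple junctions only, short-time existence is due to Bronsard–Reitich [BR] for curves, and to Depner–Garcke–Kohsaka [DGK] and Schulze–White [SW] in higher dimensions. With higher junctions, weak solutions exist [KT, SW]. Hensel and Laux [HL] note that, with quadruple points, short-time existence of regular solutions has not been established.
- For surface diffusion with the junction conditions of [GN], Garcke and Gößwein [GG1] proved short-time existence with triple junctions only.
- Stability under surface diffusion is known for spheres [EMS], lenses [AAG1], planar double bubbles [AAG2] and double bubbles in all dimensions [GG2].
- On the static side, Di Matteo [D] classified the Jacobi fields of double bubbles. Milman and Xu [MX] proved that all standard bubbles have nonnegative second variation. Their global minimality is proved in [MN] for $k\le\min(4,d)$ and in the preprint [W] in general. We do not use global minimality.

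### Definitions

Let $p_0,\dots,p_k\in\mathbb R^d$ have mutual distances $1$. Put
$$K_i=\{x:\ p_i\cdot x\ge p_j\cdot x\ \text{ for all }j\},\qquad K_{ij}=K_i\cap K_j,\qquad T_k=\bigcup_{i<j}K_{ij}.$$
The *spine* of $T_k$ is $\bigcap K_i$. In $\mathbb R^3$, the cones $T_1,T_2,T_3$ are the plane, the triple junction and the tetrahedral cone.

Let $0<\beta<1$. A *$C^{1,\beta}$ cluster* is a finite family of disjoint open cells $\Omega_i$ whose closures cover $\mathbb R^d$, with $\Gamma=\bigcup\partial\Omega_i$ compact. Near each point of $\Gamma$, we require a $C^{1,\beta}$ diffeomorphism carrying the cells of some $T_k$ to $k+1$ distinct cells of the family.

Write $\Sigma_{ij}=\partial\Omega_i\cap\partial\Omega_j$ for the sheets and $\Sigma_{ijl}$ for the triple junctions. Let $\nu_{ij}$ be the unit normal from $\Omega_i$ to $\Omega_j$, and $\mathbf n$ the outer conormal of a sheet. The cluster is *Plateau* if $\nu_{ij}+\nu_{jl}+\nu_{li}=0$ on $\Sigma_{ijl}$. All its tangent cones are then isometric to cones $T_k$.

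A *field* is a family of functions $u_{ij}=-u_{ji}$ on the sheets with $u_{ij}+u_{jl}+u_{li}=0$ on $\Sigma_{ijl}$. The symbols $\int$ and $\int_\partial$ denote sums of integrals over the sheets and over their boundaries. The mean curvature $H=\operatorname{div}\nu$ is understood weakly on each sheet.

Let $\Gamma_t=X(t)(\Gamma)$ be Plateau clusters, where the $X(t)$ are diffeomorphisms of $\mathbb R^d$. Put $V=\partial_tX\cdot\nu$. We consider two flows, of order $m$:

- **Mean curvature flow** ($m=2$): $V=-H$.
- **Surface diffusion** ($m=4$): $H$ is a field, and $\int V\varphi=-\int\nabla H\cdot\nabla\varphi$ for all $H^1$ fields $\varphi$.

The second condition says that $V=\Delta H$ and that the three fluxes $\partial_{\mathbf n}H$ agree at each junction. Surface diffusion preserves the volumes of the cells and satisfies $\frac d{dt}\operatorname{Area}=-\int|\nabla H|^2$.

For $0<\alpha<\beta$ and $h>0$ put
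$$\|f\|_{0,h}=\|f\|_\infty+h^\alpha[f]_\alpha,\qquad \|f\|_{1,h}=h^{-1}\|f\|_\infty+\|\nabla f\|_{0,h}.$$
A flow starting from $\Gamma$ is *regular* if $X-\mathrm{id}$, and for $m=4$ also $H\circ X$, are smooth functions of $t>0$ with values in $C^{1,\alpha}$, and if for small $t$ and all $j\ge0$
$$\|(t\partial_t)^j(X-\mathrm{id})\|_{1,h}+h^2\|(t\partial_t)^j(H\circ X)\|_{1,h}\le C_jh^\beta,\qquad h=t^{1/m}.\tag{1.1}$$
The second term is omitted when $m=2$. Condition (1.1) is automatic if the smoothness in $t$ extends to $t=0$.

### Results

**Theorem 1.** For each $d\ge3$ there is $\alpha_d>0$ with the following property. Let $\Gamma\subset\mathbb R^d$ be a $C^{1,\beta}$ Plateau cluster and $0<\alpha<\min(\beta,\alpha_d)$. Then each of the two flows has a regular solution starting from $\Gamma$ on some interval $[0,T]$. Any two regular solutions, whatever their exponents and parametrizations, have the same cells as long as both exist. One can take
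$$\alpha_3=\frac{\pi}{\arccos(-1/3)}-1\approx0.644.$$

A Plateau cluster is *stationary* if $H_{ij}=c_i-c_j$ for constants $c_i$. A stationary cluster is a *local minimizer* if no diffeomorphism that is $C^1$-close to the identity and preserves the cell volumes decreases its area.

A *standard $k$-bubble*, $1\le k\le d+1$, is obtained as follows. Partition $S^d$ by $T_k\subset\mathbb R^{d+1}$, project stereographically from an interior point of a cell, and apply a similarity.

**Theorem 2.** Let $\Gamma$ be a $C^{1,\beta}$ Plateau cluster with connected cells, and let $\alpha$ be as above. Let $\Psi$ be a diffeomorphism such that $\Psi(\Gamma)$ is Plateau. Assume one of the following:

- **(a)** $\Gamma$ is a local minimizer and $\Psi$ preserves the cell volumes.
- **(b)** $\Gamma$ is a standard $k$-bubble. No condition on the volumes is imposed.

If $\|\Psi-\mathrm{id}\|_{C^{1,\beta}}$ is small, surface diffusion starting from $\Psi(\Gamma)$ exists for all time. It has the form $X(t)(\Gamma)$, where $X(t)$ converges in $C^{1,\alpha}$ as $t\to\infty$, and $\sup_t\|X(t)-\mathrm{id}\|_{C^{1,\alpha}}\to0$ as $\Psi\to\mathrm{id}$ in $C^{1,\beta}$.

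In case (a), the limit is stationary and has the area and volumes of $\Gamma$. In case (b), the limit is a standard $k$-bubble and the convergence is exponential.

Connectedness of the cells can always be arranged by relabelling. By Taylor's theorem [T], a perimeter-minimizing cluster of prescribed volumes in $\mathbb R^3$ is a $C^{1,\beta}$ Plateau cluster. Hence **every isoperimetric cluster in $\mathbb R^3$, with any number of bubbles, is stable in the sense of (a).**

Two obstacles separate these results from the triple junction theory. First, the linearized problem on $T_3$ has solutions of degree $1+\alpha_3<2$, so the usual $C^{2,\alpha}$ and $C^{4,\alpha}$ estimates fail. Second, rotations create a resonance at degree one, so even $C^{1,\alpha}$ estimates need compatibility conditions at the higher junctions. We identify these conditions and write the nonlinear junction laws in a form that satisfies them identically.

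## 2. Algebra at the junctions

**Lemma 3.** There is a linear map taking fields $u$ on $T_k$ to vector fields $\xi$ on $\mathbb R^d$, with $\nu_{ij}\cdot\xi=u_{ij}$ on $K_{ij}$. It is bounded in $C^0$, $C^\alpha$, $C^1$ and $C^{1,\alpha}$, and it takes sheetwise linear fields to linear maps. The value $\xi(x)$ depends only on $u$ in $B_{C|x|}$.

*Proof.* Since $\nu_{ij}=p_j-p_i$, it suffices to find functions $\phi_0=0,\phi_1,\dots,\phi_k$ on $\mathbb R^d$ with $\phi_j-\phi_i=u_{ij}$ on $K_{ij}$.

Suppose $\phi_i$ is known for $i<j$. In linear coordinates, $K_j=[0,\infty)^k\times\mathbb R^{d-k}$. The function $\phi_j$ is prescribed on $j$ facets of this orthant, and the prescriptions agree on intersections because $u$ is a field. Extend it to $K_j$ by
$$\sum_{I\ne\emptyset}(-1)^{|I|+1}\phi_j\circ\pi_I,$$
where $I$ runs over sets of these facets and $\pi_I$ sets their coordinates to zero. Then extend across each facet by $\phi(-y)=3\phi(y)-2\phi(2y)$. ∎

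Let $\Gamma$ be Plateau. For a field $u$ and a symmetric family $s_{ij}=s_{ji}$, define on $\Sigma_{ijl}$
$$(Bu)_{ij;l}=\partial_{\mathbf n}u_{ij}-\tfrac13(\partial_{\mathbf n}u_{ij}+\partial_{\mathbf n}u_{jl}+\partial_{\mathbf n}u_{li}),\qquad(\delta s)_{ij;l}=\frac{s_{il}-s_{jl}}{\sqrt3}.$$
We have $\mathbf n_{ij}=(\nu_{jl}-\nu_{li})/\sqrt3$. For any matrix $M$, putting $s=\nu\cdot M\nu$ gives
$$\nu_{ij}\cdot M\mathbf n_{ij}=(\delta s)_{ij;l}+\tfrac1{\sqrt3}(\nu_{jl}\cdot M\nu_{li}-\nu_{li}\cdot M\nu_{jl}).\tag{2.1}$$
The last term is cyclically invariant. So $\delta(\nu\cdot M\nu)$ is the mean-free part of the triple $\nu\cdot M\mathbf n$.

Call junction data $b$ **admissible** if at every point $x$ there are numbers $s_{ij}$ with $b(x)=\delta s$ simultaneously for all triples meeting at $x$. A quadratic form can take arbitrary values on the edge vectors of a simplex. Hence Lemma 3 and (2.1) show:

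> The data $b$ are admissible if and only if, at every $x$, we have $b(x)=B\ell$ for a linear field $\ell$ on the tangent cone.

In particular, $Bu$ is admissible for every $C^1$ field $u$.

**The angle condition.** Let $X$ be a diffeomorphism. The vectors $DX^{-T}\nu_{ij}$ are positive multiples of the normals of $X(\Gamma)$, and their cyclic sums vanish. Therefore $X(\Gamma)$ is Plateau if and only if
$$\mathcal B(X):=-\tfrac12\,\delta\big(|DX^{-T}\nu|^2\big)=0.\tag{2.2}$$

**The flux condition.** There is a linear map from fields $u$ to matrix functions $M[u]$ on $\Gamma$ such that $\nabla u_{ij}$ is the tangential part of $M[u]^T\nu_{ij}$. It vanishes on constant fields and satisfies $\|M[u]\|_{0,h}\le C\|u\|_{1,h}$ for $h\le1$.

To construct it, work in a small chart. The proof of Lemma 3 gives functions $\phi_i$ with $\phi_j-\phi_i=u_{ij}$. Applied to the components of $\nu$, it also gives affinely independent $C^\beta$ vectors $P_i$ with $P_j-P_i=\nu_{ij}$. Set $M^T(P_j-P_0)=\nabla\phi_j$, and $M^T=0$ on the orthogonal complement. Patch with a partition of unity.

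If $X(\Gamma)$ is Plateau, then $\mu\circ X^{-1}$ has equal conormal derivatives at the junctions if and only if
$$\mathcal B'(X,\mu):=\delta\big(\nu\cdot M[\mu]\,DX^{-1}DX^{-T}\nu\big)=0.\tag{2.3}$$
Indeed, at a given point the new normals are $\nu'=\kappa^{-1}DX^{-T}\nu$, with a common factor $\kappa$. The new gradients are the tangential parts of $M'^T\nu'$, where $M'^T=\kappa DX^{-T}M^TDX^T$. Now apply (2.1) to $M'$.

The left sides of (2.2) and (2.3) are admissible for all $X$ and $\mu$. This will allow us to iterate.

**A gauge.** Given $\varepsilon>0$, cover $\Gamma$ by small charts $\psi_a$, defined near the vertex of the tangent cone at $x_a$, in which $|D\psi_a-I|\le\varepsilon$ and $|\nu-\nu(x_a)|\le\varepsilon$. Let $\chi_a$ be a smooth partition of unity near $\Gamma$, with supports well inside the charts. Let $\xi_a$ be the extension of $u\circ\psi_a$ from Lemma 3. Put
$$Eu=\sum_a\chi_a\,\xi_a\circ\psi_a^{-1},\qquad\theta_{ij}=\sum_a\chi_a\nu_{ij}(x_a).$$
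For $h\le h_\varepsilon$, with $C$ independent of $\varepsilon$,
$$\begin{gathered}\|Eu\|_\infty\le C\|u\|_\infty,\qquad\|Eu\|_{1,h}\le C\|u\|_{1,h},\qquad\|\theta-\nu\|_{0,h}\le C\varepsilon,\\ \|\nu\cdot Eu-u\|_\infty\le C\varepsilon\|u\|_\infty,\qquad\|\nu\cdot\nabla Eu-\nabla u\|_{0,h}\le C\varepsilon\|u\|_{1,h}.\end{gathered}\tag{2.4}$$
This holds because the leading terms are convex combinations of the local ones. Derivatives of $\chi_a$ and Hölder seminorms of $D\psi_a$ and $\nu$ come with a factor $h$ or $h^\alpha$.

## 3. Elliptic theory

The following inequality is a form of the stability theorem of Milman and Xu [MX], who also use a Bochner argument. We give a short proof that includes the equality case.

**Lemma 4.** Let $n\ge2$ and $T_k\subset\mathbb R^{n+2}$. Suppose $W=1-e\cdot x$ is positive on $T_k\cap S^{n+1}$. Let $u$ be a nonconstant field on $T_k\cap S^{n+1}$ with bounded gradient, such that
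$$\int W^{-n}\nabla u\cdot\nabla\varphi=\Lambda\int W^{-n-1}u\varphi$$
for all $H^1$ fields $\varphi$. Then $\Lambda\ge n$. If $\Lambda=n$, then $u_{ij}=\nu_{ij}\cdot(Mx+b)$ for an antisymmetric matrix $M$ and a vector $b$.

*Proof.* We have $Bu=0$ and
$$W\Delta u-n\nabla W\cdot\nabla u=-\Lambda u.\tag{3.1}$$
The field $u$ is smooth up to points where exactly three cells meet. To see this, identify the three sheets by rotations: their sum satisfies a Dirichlet condition, and their differences satisfy Neumann conditions.

Let $S$ be the trace-free Hessian of $u$. On the unit $n$-sphere, $\nabla^2W=(1-W)g$ and $\operatorname{div}S=\frac{n-1}n\nabla(\Delta u+nu)$. Differentiating (3.1) gives $W\nabla(\Delta u+nu)-nS\nabla W=(n-\Lambda)\nabla u$, that is,
$$\operatorname{div}(W^{1-n}S)=\tfrac{n-1}n(n-\Lambda)W^{-n}\nabla u.\tag{3.2}$$

We claim that the cyclic sum $\sum S(\mathbf n,\nabla u)$ vanishes at a junction. The junction is totally geodesic. So for $\tau$ tangent to it, $S(\mathbf n,\tau)=\partial_\tau\partial_{\mathbf n}u$ is the same on the three sheets, while $\sum\partial_\tau u=0$. Since $\sum\mathbf n=0$, equation (3.1) gives $\sum\Delta u=0$. The Laplacians along the junction also sum to zero. Hence $\sum S(\mathbf n,\mathbf n)=0$, and the claim follows because $\partial_{\mathbf n}u$ is the same on the three sheets.

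The higher junctions have codimension at least two in the sheets. Choose cutoffs $\zeta\to1$ that vanish near them, with $\int|\nabla\zeta|^2\to0$. Test (3.2) with $\zeta^2\nabla u$. Since $\nabla u$ is bounded, Cauchy–Schwarz removes the cutoff term in the limit, and
$$\int W^{1-n}|S|^2=\tfrac{n-1}n(\Lambda-n)\int W^{-n}|\nabla u|^2.$$
Thus $\Lambda\ge n$.

If $\Lambda=n$, then $S=0$, so $u$ is the restriction of an affine function on each sheet. Its constant and linear parts are separately fields, because the junctions have positive dimension. So $u=\nu\cdot(Mx+b)$ by Lemma 3. By (2.1), all the numbers $\nu_{ij}\cdot M\nu_{ij}$ are equal. Subtracting a multiple of $I$ does not change $u$ and makes them zero. The compression of $M$ to the span of the normals is then antisymmetric. The components of $Mx$ orthogonal to this span are irrelevant, so $M$ can be chosen antisymmetric. ∎

Now consider the problem
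$$-\Delta u=f+\operatorname{div}F\quad\text{on the sheets},\qquad Bu=b.\tag{3.3}$$
An $H^1$ field $u$ is a weak solution if, for all test fields $\varphi$,
$$\int(\nabla u+F)\cdot\nabla\varphi=\int f\varphi+\int_\partial(b+F\cdot\mathbf n)\varphi.$$
For $u\in C^1$, continuous $F$ and bounded $f$, this is equivalent to (3.3) by the Gauss–Green formula.

**Proposition 5 (Schauder estimate).** There is $\alpha_d>0$, with $\alpha_3$ as in Theorem 1, such that the following holds for $\alpha<\alpha_d$. Let a piece of a Plateau cluster be parametrized by $\psi$ on $T_k\cap B_1(x_0)$. Let $u$ be a weak solution of (3.3) there, with $b$ admissible. Suppose
$$\|D\psi\|_{C^\alpha}+\|D\psi^{-1}\|_\infty+\|u\|_{H^1}+\|F\|_{C^\alpha}+\|b\|_{C^\alpha}\le K,\qquad|f|\le K(1+|u|+|\nabla u|).$$
Then $\|u\|_{C^{1,\alpha}(B_{1/2}(x_0))}\le C(K,\alpha,d)$ on each closed sheet.

*Proof.* We use induction on $k$, in all dimensions at once. The case $k=1$ is the classical interior estimate.

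*Step 1: homogeneous solutions.* Call a weak solution on $T_k$ with zero data *harmonic*. The Dirichlet form on fields on $T_k\cap S^{d-1}$ has compact resolvent. By separation of variables, every harmonic field in a ball about $0$ is an orthogonal sum of homogeneous harmonic fields. Their degrees $\gamma\ge0$ form a discrete set.

We claim that those of degree $\gamma\le1$ are sheetwise affine. By difference quotients, a derivative along the spine is an $H^1_{\rm loc}$ harmonic field of degree $\gamma-1$. It is therefore constant, and zero if $\gamma<1$. After subtracting a linear field, we may assume that there is no spine, so that $T_k\subset\mathbb R^k$. Let $\gamma>0$.

For $k=2$ the claim is immediate.

For $k=3$, the link is the complete graph on four vertices, with edges of length $L=\arccos(-1/3)$. Orient each edge by rotating its normal. The derivative $w$ of the eigenfunction along the edges is then continuous on the graph. It solves $-w''=\gamma^2w$, and its outgoing derivatives sum to zero at each vertex. If $0<\gamma L<\pi$, its vertex values are not all zero and satisfy
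$$\sum_{q\ne p}w(q)=3\cos(\gamma L)\,w(p).$$
The adjacency matrix has eigenvalues $3$ and $-1$, so $\gamma=1$. A harmonic function of degree one on a sector is linear. The next degree is $\pi/L$. It does occur, since the six Neumann modes of the edges are subject to only four linear constraints.

For $k\ge4$, at most $k$ cells meet away from the origin, so by induction the gradient is bounded on the link. Apply Lemma 4 with $e=0$, $n=k-2$ and $\Lambda=\gamma(\gamma+n-1)$. It gives $\gamma\ge1$, with equality only for linear fields. This proves the claim.

Choose $\alpha_d\le1$ so that no $T_k\subset\mathbb R^d$ has a degree in $(1,1+\alpha_d)$. On $T_1$ and $T_2$ the degrees are integers, by reflection. This gives the stated value of $\alpha_3$.

*Step 2: decay at a point $y$ of the spine.* After a linear change of coordinates, the metric is Euclidean at $y$ and the cone is the tangent cone. By admissibility, the set of affine fields $\ell$ on this cone with $B\ell=b(y)$ is nonempty. Let $\ell_r$ attain the minimum over this set in
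$$\omega(r)^2=\min_\ell\ r^{1-d}\int_{B_r(y)}|\nabla(u-\ell)|^2+r^{-2}|u-\ell|^2,$$
and let $|\ell_r|$ be the size of its coefficients.

Freeze the metric, $F$ and $b$ at $y$. A constant $F$ contributes nothing to the weak formulation. By the Poincaré and trace inequalities, $u-\ell_r$ differs from its harmonic replacement in $B_r(y)$ by at most $Cr^\alpha(1+|\ell_r|+\omega(r))$, in the norm defining $\omega$. Step 1 gives, for $0<\vartheta<1$,
$$\omega(\vartheta r)\le C\vartheta^{\alpha_d}\omega(r)+C_\vartheta r^\alpha(1+|\ell_r|+\omega(r)),\qquad|\ell_{\vartheta r}-\ell_r|\le C_\vartheta\,\omega(r).$$
Fix $\vartheta$ with $C\vartheta^{\alpha_d}\le\vartheta^\alpha/4$, and iterate from a small fixed radius. Since $\sum_j\vartheta^{j\alpha}<\infty$, the $\ell_r$ stay bounded and $\omega(r)\le Cr^\alpha$. Hence they converge to an affine field $\ell^y$, and the same decay holds with $\ell^y$ in place of $\ell_r$. Comparing at scale $|y-y'|$ gives $|\nabla\ell^y-\nabla\ell^{y'}|\le C|y-y'|^\alpha$ in the original chart.

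*Step 3: other points.* A ball whose radius is a small multiple of its distance from the spine misses one of the cells, so the inductive hypothesis applies in it. This handles points at a fixed distance from the spine.

Let $x$ be at a small distance $\rho$ from the spine, with nearest point $y$. By Step 2, the field $\rho^{-1-\alpha}(u-\ell^y)(y+\rho\,\cdot)$ satisfies the hypotheses of the proposition uniformly in $\rho$. Here we use that $b-B\ell^y$ is admissible and vanishes at $y$, and that the value at $y$ can be subtracted from the divergence-form data. By induction,
$$|\nabla u-\nabla\ell^y|\le C\rho^\alpha,\qquad[\nabla u]_\alpha\le C\qquad\text{on }B_{c\rho}(x).$$
Together with the last estimate of Step 2, this proves the proposition. ∎

For zero data, we can subtract a constant field and use Poincaré's inequality. This gives
$$\sup_{B_{cr}(x)}|\nabla u|^2\le Cr^{1-d}\int_{B_r(x)}|\nabla u|^2.\tag{3.4}$$

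For a distribution $q$ on the open sheets, put
$$\|q\|_{-1,h}=\inf\{h\|f\|_\infty+\|F\|_{0,h}:\ q=f+\operatorname{div}F\}.$$
Mollifying $F$ at scale $h$ in charts shows that
$$\|f+\operatorname{div}F\|_{-1,h}\le Ch^\beta(\|f\|_\infty+\|F\|_{C^\beta}).\tag{3.5}$$

**Corollary 6.** Let $|\arg z|\le3\pi/4$ and $|z|=h^{-2}$, with $h$ small. For admissible $b$, the problem $(z-\Delta)u=q$, $Bu=b$ has a unique solution, and
$$\|u\|_{1,h}\le C(\|q\|_{-1,h}+\|b\|_{0,h}).$$

*Proof.* Dilate $\Gamma$ by $1/h$, so that $|z|=1$. Lax–Milgram gives a unique weak solution. Testing with $e^{-c|x-x_0|}\bar u$, for small $c$, bounds its $H^1$ norm on every unit ball by the sup norms of the data. Now apply Proposition 5, absorbing $zu$ into $f$. ∎

## 4. Existence

### The equations

Let $X$ be a diffeomorphism and $g_X$ the induced metric on the sheets of $\Gamma$. Put $N=\operatorname{cof}(DX)\nu$ and $\mathbf a=|N|g_X^{-1}$. These are analytic functions of $DX$ near $I$. Define
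$$\mathcal M(X,\mu)=-\theta\cdot\operatorname{div}(\mathbf a\nabla X)-\mu\,\theta\cdot N.$$
For surface diffusion we solve
$$\mathcal M(X,\mu)=0,\quad\mathcal B(X)=0,\quad N\cdot\partial_tX=\operatorname{div}(\mathbf a\nabla\mu),\quad\mathcal B'(X,\mu)=0.\tag{4.1}$$
For mean curvature flow we solve the first two equations with $\mu=-\partial_tX\cdot N/|N|$.

For $X\in C^{1,\alpha}$ and bounded $\mu$, the equation $\mathcal M=0$ is equivalent to $H\circ X=\mu$. Indeed, write a sheet locally as the graph of a function $\omega$ over a tangent plane. The equation says that $\operatorname{div}\Phi(x,\nabla\omega)$ is bounded, where $\Phi$ is $C^1$, and elliptic because $\theta$ is transversal. Difference quotients give $\omega\in H^2_{\rm loc}$. The mean curvature vector is then an $L^2_{\rm loc}$ normal field, so its product with $\theta$ determines it.

By (2.2) and (2.3), the system therefore describes the geometric flows.

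### Function spaces

We use weighted sup norms of the Fourier transform in time, in the spirit of the spatial norms of [LS]. With these norms, Corollary 6 is the only linear estimate needed.

Let $\sigma$ be large and $h_0=\sigma^{-1/m}$. For $\tau\in\mathbb R$, put $\lambda=\sigma+i\tau$ and $h=|\lambda|^{-1/m}$. Given a family of norms $|\cdot|_h$, consider tempered distributions $v$ supported in $t\ge0$, with continuous Fourier transform, such that
$$[\![v]\!]=\sup_\tau\ |\lambda|\,(h_0/h)^\beta\,|\hat v(\tau)|_h<\infty.$$
Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. The following facts hold with constants independent of $\sigma$.

**(F1)** *Multiplication by a Schwartz function of $\sigma t$ is bounded.* This holds because all our weights and norms vary polynomially in $\tau/\sigma$.

**(F2)** *Let $\mathfrak A$ consist of the sums $a_0+a_1(t)$, where the time-independent part $a_0$ is measured in $\|\cdot\|_{0,h_0}$, and $a_1$ is measured in $[\![\cdot]\!]$ for the family $\|\cdot\|_{0,h}$. Then $\mathfrak A$ is a Banach algebra. It acts boundedly on the spaces defined by $h^j\|\cdot\|_\infty$ and $h^j\|\cdot\|_{0,h}$, for $0\le j\le m$.*

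To prove this, use
$$\langle\tau\rangle^{-p}*\langle\tau\rangle^{-b}\le C\langle\tau\rangle^{-b}\qquad(p>1,\ 0\le b\le p),$$
which follows by splitting the integral at $|\tau'|=|\tau|/2$. Apply it in the variable $\tau/\sigma$ with $b=p-j/m$. Take $p=1+\beta/m$ for the algebra norm $\|\cdot\|_\infty$, and $p=1+(\beta-\alpha)/m$ for the algebra norm $\|\cdot\|_{0,h_0}$. Mollifying in time shows that these products are local in time and agree with pointwise products of functions.

**(F3)** *Let $|\cdot|_h$ be $\|\cdot\|_{1,h}$, or $h^2\|\cdot\|_{1,h}$ when $m=4$. If*
$$|(t\partial_t)^jv(t)|_{t^{1/m}}\le(\sigma t)^{\beta/m}\qquad(j\le2,\ 0<t<2/\sigma),$$
*then $[\![\chi(\sigma t)v]\!]\le C$. Conversely, suppose that for $j\le2$, $(t\partial_t)^jv$ agrees on $t<T\le1/\sigma$ with an element of norm at most one. Then $|v(t)|_{t^{1/m}}\le C(\sigma t)^{\beta/m}$ for $0<t<T/2$.*

For each of the three terms in $|\cdot|_h$, this compares decay $|\tau|^{-b}$ with size $t^{b-1}$, for some $b\in(0,2)\setminus\{1\}$. For the first assertion, split the Fourier integral smoothly at $t=1/|\tau|$ and integrate by parts twice. For the converse with $b>1$, use Fourier inversion and $v(0)=0$. With $b<1$, cut off $v(t_0\,\cdot)$ to $(1/2,2)$. The result and its first two derivatives have Fourier transforms of size $O(t_0^{b-1})$, so Fourier inversion applies again.

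### The fixed point

Let $X_0$ be a $C^{1,\alpha}$ diffeomorphism with $X_0(\Gamma)$ Plateau. Let $c$ be a constant field in a fixed bounded set, and let $Y(t)$ be an ambient vector field. We seek
$$X=X_0+Y+Eu,\qquad\mu=c+w.$$
The term $Y$ is needed only for uniqueness. We measure $Y$ using $\|\cdot\|_{1,h}$, and $U=(u,w)$ using $\|u\|_{1,h}+h^2\|w\|_{1,h}$. For $m=2$, take $c=0$ and omit $w$.

**Proposition 7.** Fix $\varepsilon$ small. There is $C_0$ such that the following holds for all large $\sigma$. Suppose $\|DX_0-I\|_{0,h_0}\le\varepsilon$ and
$$\varrho:=[\![Y]\!]+\sup_{h\le h_0}(h_0/h)^\beta\|\mathcal M(X_0,c)\|_{-1,h}\le\varepsilon/C_0.$$

1. There is a solution on $0<t<1/\sigma$ with $[\![U]\!]\le C\varrho$, depending smoothly on $Y$. Any solution on $t<T\le1/\sigma$ with norm at most $\varepsilon$ agrees with it there.
2. If all $[\![(t\partial_t)^jY]\!]$ are finite, then for $0<t<1/(4\sigma)$ and all $j$,
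$$|(t\partial_t)^jU(t)|_{t^{1/m}}\le C_j(\sigma t)^{\beta/m}.$$
If $Y=0$, then $C_j=O(\varrho)$.

Here solutions are understood as distributions across $t=0$, with the residual $\mathcal M(X_0,c)$ switched on at $t=0$.

*Proof.* For $m=2$, let $Lu=(\partial_tu-\Delta u,Bu)$. For $m=4$, let
$$LU=(-\Delta u-w,\ Bu,\ \partial_tu-\Delta w,\ Bw)=(q_1,b_1,q_2,b_2).$$
Measure the data using $\|q_1\|_{-1,h}+\|b_1\|_{0,h}+h^2(\|q_2\|_{-1,h}+\|b_2\|_{0,h})$, with $b_1,b_2$ admissible.

Replace $\partial_t$ by $\lambda$, where $\operatorname{Re}\lambda\ge\sigma$. For $m=4$ and $\zeta=\pm i\sqrt\lambda$, the system decouples:
$$(-\zeta-\Delta)(u+w/\zeta)=q_1+q_2/\zeta,\qquad B(u+w/\zeta)=b_1+b_2/\zeta.$$
So for both flows, Corollary 6 gives an inverse that is holomorphic in $\lambda$ and uniformly bounded in the $h$-norms. The Laplace transform then defines $L^{-1}$, which is causal by the Paley–Wiener theorem. By (F1), applied to $e^{-\sigma t}$ on $t\ge0$ and to $\chi(\sigma t)e^{\sigma t}$, the operator $\chi(\sigma t)L^{-1}$ is bounded for $[\![\cdot]\!]$. The bound is independent of $\varepsilon$ and $\sigma$.

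Write the system as $LU=G+R(U,Y)$, where $R(0,0)=0$ and the only nonzero component of $G$ is $-1_{t>0}\chi(\sigma t)\mathcal M(X_0,c)$. Then $[\![G]\!]\le C\varrho$.

On the set $[\![U]\!],[\![Y]\!]\le\varepsilon$, we have $DX=I+O(\varepsilon)$ in $\mathfrak A$. By (F2), $R$ is analytic there, and its boundary components are admissible. We claim that
$$\|D_YR\|\le C,\qquad\|D_UR\|\le C\varepsilon+C_\varepsilon h_0^\alpha.\tag{4.2}$$
The first bound follows from (F2). For the second, apply (2.4) at each frequency, together with (F2):

- The derivative of the flux $\theta\cdot\mathbf a\nabla X$ is $\nu\cdot\nabla Eu+O(\varepsilon)DEu$. This differs from $\nabla u$ by $O(\varepsilon)$ in operator norm.
- The terms containing $\nabla\theta$ or $c$ are not differentiated. They gain a factor $h\le h_0$ in $\|\cdot\|_{-1,h}$.
- The time derivatives are controlled in $h^{m-1}\|\cdot\|_\infty$, because $|\tau|\le h^{-m}$. In this norm, $N\cdot E\partial_tu-\partial_tu$ is $O(\varepsilon)$ relative to $u$. So is the corresponding term for $m=2$.
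- The terms $(\theta\cdot N-1)w$, $(\mathbf a-I)\nabla w$ and $\mathcal B'(X,w)-Bw$ have coefficients that are $O(\varepsilon)$ in $\mathfrak A$.
- The derivative of $\mathcal B$ is $\delta(\nu\cdot DEu\,\nu+O(\varepsilon)DEu)$. By (2.1), this differs from $Bu$ by $O(\varepsilon)$.
- Every remaining term is $DEu$ times one of $w$, $\nabla w$, $M[w]$ or $\partial_tX$, with a bounded coefficient. These factors are $O(\varepsilon)$ in the relevant spaces.

This proves (4.2). For small $\varepsilon$ and then large $\sigma$, the map $U\mapsto\chi(\sigma t)L^{-1}(G+R(U,Y))$ is a contraction of the $\varepsilon$-ball. If $\tilde U$ solves the system on $t<T$, the elements of the ball that agree with $\tilde U$ there form a closed set. By causality this set is invariant, so it contains the fixed point. This proves part 1.

For part 2 we use Angenent's parameter trick [A]. For $\kappa$ near $1$, replace $\partial_t$ by $\kappa^{-1}\partial_t$ and $Y$ by $Y(\kappa\,\cdot)$. This is a further small perturbation, and its fixed point $U^\kappa$ is smooth in $\kappa$. By uniqueness, $U^\kappa(t)=U(\kappa t)$ for $t<1/(2\sigma)$. Differentiate in $\kappa$ and apply (F3). If $Y=0$, then $U^\kappa$ is holomorphic in $\kappa$ on a fixed disc and has norm $O(\varrho)$, so Cauchy's estimates give $C_j=O(\varrho)$. ∎

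Take $X_0=\mathrm{id}$, $c=0$ and $Y=0$. By (3.5), $\varrho\le C_\varepsilon h_0^\beta$, which is small for large $\sigma$. This proves the existence part of Theorem 1.

## 5. Geometric uniqueness

Let $X^0,X^1$ be regular flows starting from $\Gamma$. Decreasing the exponents, we may assume that they share the same $\alpha<\beta$, with $\alpha<\alpha_d$ and $\Gamma$ of class $C^{1,\beta}$. Apply Proposition 7 with $X_0=\mathrm{id}$, $c=0$ and
$$Y_s=\chi(\sigma t)\big((1-s)X^0+sX^1-\mathrm{id}\big),\qquad0\le s\le1.$$
By (F3), this is possible for large $\sigma$. We obtain a smooth family of regular flows $X^s$ with uniform bounds. At $s=0,1$, the given flows are small solutions with $u=0$. So by part 1, the family joins them.

Fix $s$ and work on $\Gamma_t=X^s(t)(\Gamma)$. Decompose
$$Z=\partial_sX=v\nu+Z^\top,\qquad\partial_tX=V\nu+P.$$
We show that $v=0$ for small $t$. Put $h=t^{1/m}$. By (1.1), $X$ is bounded in $C^{1,\alpha}$ and
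$$|\partial_tX|+h|\nabla\partial_tX|\le Ch^{1+\beta-m},\qquad\|H\|_{0,h}\le Ch^{\beta-1}.\tag{5.1}$$
For $m=4$ we also have $|\nabla H|\le Ch^{\beta-2}$.

**Step 1: curvature.** Let $\rho$ be the distance to the set where at least four cells meet. We claim that away from this set the sheets are $C^{2,\alpha}$ up to their boundaries, and that $A=\nabla\nu$ satisfies
$$|A|\le C(h^{\alpha-1}+\rho^{\alpha-1}).\tag{5.2}$$

Rescale a ball of radius $r=c\min(h,\rho)$ to unit size. It meets at most three cells. The cluster is now $O(r^\alpha)$-close in $C^{1,\alpha}$ to $T_1$ or $T_2$, and $\|H\|_{C^\alpha}=O(r^\alpha)$. In the interior, Schauder theory applies.

Near a triple junction we use a partial hodograph transform, as in [KNS]. Let $\nu_i,\mathbf n_i$, $i=1,2,3$, be the cyclic normals and the conormals of $T_2$. Parametrize the sheets over one half-space $\{(z,y):y\ge0\}$ by
$$z+(\xi\cdot\mathbf n_i-y)\mathbf n_i+u_i\nu_i,\qquad\xi=\tfrac23\sum_ju_j\nu_j.$$
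The pointwise implicit function theorem, applied to the three graph equations, gives $u$ with $\|u\|_{C^{1,\alpha}}=O(r^\alpha)$. It solves
$$\operatorname{div}(\mathbf a_i(\nabla u)\nabla u_i)=f_i,\qquad\text{with}\quad\sum u_i=0,\quad Bu=Q(\nabla u)\quad\text{on }y=0.$$
Here $\mathbf a_i$ and $Q$ are smooth, $\mathbf a_i(0)=I$, $Q$ vanishes to second order, and $\|f\|_{C^\alpha}=O(r^\alpha)$.

Difference quotients in $z$ solve a small $C^\alpha$ perturbation of (3.3) on $T_2$, with divergence-form data of size $O(r^\alpha)$. Proposition 5 and the usual absorption on nested balls bound them by $O(r^\alpha)$ in $C^{1,\alpha}$. The equation then bounds $\partial_y^2u$. Scaling back gives (5.2).

Write $\|\cdot\|$ for the $L^2$ norm. From (5.2) we obtain, for sheetwise $H^1$ functions $\psi$,
$$\int|A|^2\psi^2+\int_\partial|A|\psi^2\le Ch^\alpha\big(\|\nabla\psi\|^2+h^{-2}\|\psi\|^2\big).\tag{5.3}$$
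Indeed, a sheet is locally an orthant times a Euclidean space, and $\rho^{\alpha-1}\le C+C\sum_{a<b}|(y_a,y_b)|^{\alpha-1}$ in the orthant coordinates. On two-dimensional slices, $|y|^{2\alpha-2}$ is locally in some $L^p$ with $p>1$, and so is $|y|^{\alpha-1}$ on lines. The two-dimensional Sobolev and trace inequalities at scale $h$ give (5.3).

**Step 2: linearization.** By Step 1, $v$ is a bounded $H^1$ field. The sheets are $C^3$ in the interior, since $H$ is locally $C^{1,\alpha}$ there. Derivatives in $s$ and $t$ are taken at fixed points of $\Gamma$. The standard variation formulas give
$$H':=\partial_sH-Z^\top\!\cdot\nabla H=-\Delta v-|A|^2v,\qquad\partial_tv-P\cdot\nabla v=\partial_sV-Z^\top\!\cdot\nabla V.\tag{5.4}$$
The first holds in distributions, by $C^1$ approximation of $Z$.

Differentiate $\sum\nu=0$ in $s$ and along the junction. This shows that $\partial_{\mathbf n}v-A(\mathbf n,\mathbf n)Z\cdot\mathbf n$ is the same on the three sheets. Also $Z\cdot\mathbf n_{ij}=(v_{jl}-v_{li})/\sqrt3$. So $|Bv|\le C|A||v|$, where absolute values at a junction are maxima over the three sheets. Using the cutoffs of Lemma 4, we get for bounded $H^1$ fields $\psi$
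$$\int H'\psi=\int\nabla v\cdot\nabla\psi+O\Big(\int|A|^2|v||\psi|+\int_\partial|A||v||\psi|\Big).\tag{5.5}$$

For mean curvature flow, (5.4) reads $\partial_tv=P\cdot\nabla v-H'$. Then (5.1), (5.3) and (5.5) give, for small $t$,
$$\tfrac12\tfrac d{dt}\|v\|^2\le-\|\nabla v\|^2+Ch^\alpha\big(\|\nabla v\|^2+h^{-2}\|v\|^2\big)\le Ct^{-1+\alpha/2}\|v\|^2.$$
Since $v\to0$ as $t\to0$, Gronwall's lemma gives $v=0$.

**Step 3: surface diffusion.** Solve $(1-\Delta)\varphi=v$, $B\varphi=0$ on $\Gamma_t$. By Proposition 5, $\varphi\in C^{1,\alpha}$. Put
$$I=\int v\varphi=\|\varphi\|_{H^1}^2,\qquad D^2=\|\nabla v\|^2+h^{-4}I.$$
We have $\|v\|^2\le I^{1/2}\|v\|_{H^1}$. Together with the trace inequality, this gives the first three of the bounds
$$\|\varphi\|_{H^1}\le h^2D,\quad\|v\|\le ChD,\quad\|v\|_{L^2(\partial)}\le Ch^{1/2}D,\quad\|\nabla\varphi\|_{L^2(\partial)}\le Ch^{3/2}D.\tag{5.6}$$

For the fourth, let $r_j=2^{-j}h$, and let $\varphi_j$ be the harmonic replacement of $\varphi$ in $B_{r_j}(x)$. Then $\|\nabla(\varphi-\varphi_j)\|\le Cr_j\|\Delta\varphi\|_{L^2(B_{r_j}(x))}$. Applying (3.4) to $\varphi_0$ and to each $\varphi_{j+1}-\varphi_j$ gives
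$$|\nabla\varphi(x)|\le Ch^{\frac{1-d}2}\|\nabla\varphi\|_{L^2(B_h(x))}+C\sum_jr_j^{\frac{3-d}2}\|\Delta\varphi\|_{L^2(B_{r_j}(x))}.$$
Hence $\|\nabla\varphi\|_{L^2(\partial)}\le Ch^{-1/2}\|\nabla\varphi\|+Ch^{1/2}\|\Delta\varphi\|$, as required.

In the next two formulas, hold $\varphi\circ X$ fixed. The second identity in (5.4) gives
$$\tfrac d{dt}\int v\varphi=\tfrac d{ds}\int V\varphi+\int(VZ^\top-vP)\cdot\nabla\varphi.$$
There is no boundary term, because $vP\cdot\mathbf n-VZ\cdot\mathbf n$ is the same on the three sheets. It is the determinant of the projections of $Z$ and $\partial_tX$ onto the normal plane of the junction.

Let $\mathbb T=\nabla H\otimes\nabla\varphi+\nabla\varphi\otimes\nabla H-(\nabla H\cdot\nabla\varphi)g$. This tensor is continuous, and $\operatorname{div}\mathbb T=V\nabla\varphi+\Delta\varphi\nabla H$. Differentiate the weak flow equation and integrate by parts:
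$$\begin{aligned}\tfrac d{ds}\int V\varphi&=-\int\nabla\partial_sH\cdot\nabla\varphi+\int\mathbb T:\nabla Z\\&=\int H'\Delta\varphi-\int VZ^\top\!\cdot\nabla\varphi+\int v\,\mathbb T:A+\int_\partial\mathbb T(\mathbf n,Z^\top).\end{aligned}$$
In the last term, the component of $Z$ along the junction cancels, because $H$ and $\varphi$ are fields with $BH=B\varphi=0$. What remains is $O(|v||\nabla H||\nabla\varphi|)$.

Now insert $\Delta\varphi=\varphi-v$ and use (5.1), (5.3), (5.5) and (5.6). The time dependence of the metric adds $O(h^{\beta-4}I)$ to $I'$. For small $t$ we obtain
$$\tfrac12I'\le-\|\nabla v\|^2+Ch^\alpha D^2\le Ct^{-1+\alpha/4}I.$$
Again $v=0$.

Thus for small $t$ the cells do not depend on $s$. A regular flow restarted at a positive time is regular, and the set of times at which the cells agree is closed. This completes the proof of Theorem 1. ∎

## 6. Stability

Let $\Gamma$ be as in Theorem 2, with $H=c^*$. Fix $\varepsilon$, $\sigma$ and $E$ as in Proposition 7, using smooth charts in case (b). Constants may now depend on these choices.

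Every field with zero gradient has the form $c_i-c_j$. To see this, add up its jumps along generic paths. The junction condition makes the sum homotopy invariant, $\mathbb R^d$ is simply connected, and the cells are connected. We normalize $c_i=0$ on the unbounded cell.

For a Plateau cluster $\Gamma'$ near $\Gamma$ with bounded mean curvature, put
$$\eta(\Gamma')=\min_c\|H-c\|_\infty,$$
where the minimum is over constant fields.

**Lemma 8.** If $\varrho=\|\Psi-\mathrm{id}\|_{C^{1,\alpha}}$ is small, there is a field $u$ with $\|u\|_{C^{1,\alpha}}\le C\varrho^{\beta-\alpha}$ and $\Psi(\Omega_i)=(\mathrm{id}+Eu)(\Omega_i)$ for all $i$.

*Proof.* Near $\Sigma_{ij}$ put $g_{ij}=\sum_a\chi_a\,\nu_{ij}(x_a)\cdot\psi_a^{-1}$. These $C^{1,\beta}$ functions have zero cyclic sums near the junctions. Locally, $\Omega_i$ is the set where $g_{ij}<0$ for all adjacent $j$. On $\Sigma_{ij}$ we have $g_{ij}=0$ and $\|\nabla g_{ij}-\nu_{ij}\|_{0,h_0}\le C\varepsilon$.

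Put $\Theta_u=\Psi^{-1}\circ(\mathrm{id}+Eu)$. The map $u\mapsto u-g\circ\Theta_u$ takes fields to fields. If $\|u\|_\infty\le C\varrho$ and $\nabla u$ is bounded, interpolation gives
$$\|\nabla(g\circ\Psi^{-1})\circ(\mathrm{id}+Eu)-\nabla g\|_{C^\alpha}\le C\varrho^{\beta-\alpha}.$$
By (2.4), the map therefore preserves a set $\{\|u\|_\infty\le C\varrho,\ \|u\|_{1,h_0}\le C'\varrho^{\beta-\alpha}\}$ and contracts it in the sup norm. This set is complete for that norm. So there is $u$ with $g_{ij}\circ\Theta_u=0$ on $\Sigma_{ij}$.

Locally, $\Omega_i$ is an orthant in coordinates that include the functions $-g_{ij}$. The function $g_{ij}\circ\Theta_u$ is $C^1$-close to $g_{ij}$ and vanishes on the same facet, so it has the same sign on $\Omega_i$. Thus $\Theta_u(\Omega_i)\subset\Omega_i$ for all $i$. Equality holds because $\Theta_u$ is a diffeomorphism of $\mathbb R^d$. ∎

The next lemma uses Simon's finite-dimensional reduction [S].

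**Lemma 9.** Let $\Gamma'=\Psi(\Gamma)$ be Plateau, with $\|\Psi-\mathrm{id}\|_{C^{1,\alpha}}$ and $\eta=\eta(\Gamma')$ small.

In case (a), suppose that the volumes agree, and put $\mathcal E=\operatorname{Area}(\Gamma')-\operatorname{Area}(\Gamma)\ge0$. Then $\mathcal E^{1-\vartheta}\le C\eta$ for some fixed $\vartheta\in(0,\frac12]$.

In case (b), let $\mathcal E$ be the area of $\Gamma'$ minus that of a nearby standard bubble with the same volumes. Then
$$-o(1)\eta^2\le\mathcal E\le C\eta^2,$$
where $o(1)\to0$ as $\Psi\to\mathrm{id}$ and $\eta\to0$. If $\eta=0$, then $\Gamma'$ is a standard bubble.

*Proof.* For $z=(u,c)$, define the analytic maps
$$\mathcal F(z)=\big(\mathcal M(\mathrm{id}+Eu,c),\ \mathcal B(\mathrm{id}+Eu)\big),\qquad\mathcal A(z)=\operatorname{Area}(u)-\sum_ic_i\big(\operatorname{Vol}_i(u)-\operatorname{Vol}_i(0)\big).$$
Here $u\in C^{1,\alpha}$, and $\mathcal F$ takes values in the data space of Corollary 6.

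Let $z^*=(0,c^*)$. By the estimates proving (4.2), $D_u\mathcal F(z^*)+(h_0^{-2},0)$ is a small perturbation of the isomorphism $(h_0^{-2}-\Delta,B)$. The added term is compact, so $D\mathcal F(z^*)$ is Fredholm.

Let $\Pi$ be a projection onto its range. Near $z^*$, the set $\mathcal N=\{\Pi\mathcal F=0\}$ is a finite-dimensional analytic manifold tangent to $\ker D\mathcal F(z^*)$, and $\operatorname{dist}(z,\mathcal N)\le C\|\mathcal F(z)\|$.

Represent $\Gamma'$ by $z=(u,c)$, with $u$ from Lemma 8 and $c$ attaining $\eta$. The first variation formula shows that $c$ is close to $c^*$. Since $\|\mathcal F(z)\|\le C\eta$, there is $z'\in\mathcal N$ with $\|z-z'\|\le C\eta$.

*Case (a).* The first variation and the volume constraint give $\|D\mathcal A(z)\|\le C\eta$. Hence $|\mathcal A(z)-\mathcal A(z')|\le C\eta^2$ and $\|D\mathcal A(z')\|\le C\eta$. The finite-dimensional Łojasiewicz inequality for $\mathcal A|_{\mathcal N}$ gives $|\mathcal A(z')-\mathcal A(z^*)|^{1-\vartheta}\le C\eta$. This proves the claim.

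*Case (b).* Let $n=d-1$. After scaling, identify $\Gamma$ with $T_k\cap S^d$. The Euclidean metric is $W^{-2}$ times the round metric, where $W=1-e\cdot x$ and $e$ is the pole. The Euclidean mean curvature is $WH_{S^d}-n\partial_\nu W$. So for a variation with spherical normal speed $v$, its derivative is
$$Jv=-W\Delta v+n\nabla W\cdot\nabla v-nv.$$
Angles are conformally invariant and the spherical sheets are totally geodesic, so the linearized angle condition is $Bv=0$.

The first variations of the volumes are the integrals $\int W^{-n-1}vc$, with $c$ a constant field. Differentiating the first variation of $\mathcal A$ gives the Hessian
$$Q(v)=\int W^{-n-1}vJv+\int_\partial W^{-n}v\,\partial_{\mathbf n}v=\int W^{-n}|\nabla v|^2-n\int W^{-n-1}v^2.$$
The last expression extends to $C^1$ variation fields by density.

The eigenfunctions in Lemma 4 have bounded gradients, by Proposition 5 applied on $\Gamma$. Hence $Q\ge0$ on variations that preserve the volumes to first order.

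If $Jv=\dot c$ is a constant field and $Bv=0$, then $v+\dot c/n$ solves (3.1) with $\Lambda=n$. By Lemma 4, $v=\nu\cdot(Mx+b)$ with $M$ antisymmetric. So every element of $\ker D\mathcal F(z^*)$ has the normal component of a conformal vector field.

For Möbius maps $\Psi$ near the identity, the equation $g\circ\Theta_u=0$ is smooth in $(\Psi,u)$. The implicit function theorem gives a smooth map $\Psi\mapsto z(\Psi)\in\mathcal F^{-1}(0)\subset\mathcal N$. Its derivative is onto the kernel, by the preceding paragraph and the injectivity of $u\mapsto\nu\cdot Eu$. Thus, near $z^*$, the manifold $\mathcal N$ consists entirely of standard bubbles.

Every constant field $v$ comes from a conformal vector field, so the volume map is a submersion on $\mathcal N$. Area is locally constant on its fibres, by stationarity. We may therefore move $z'=(u',c')$ by $O(\eta)$ within $\mathcal N$ so that it has the volumes of $\Gamma'$.

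Since $u'$ is critical for $\mathcal A(\cdot,c')$, Taylor's formula gives $\mathcal E=\frac12Q(v)+o(\eta^2)$, where $v$ is the spherical normal component of $E(u-u')$. This field is $O(\eta)$ in $C^1$ and satisfies the linearized volume constraints up to $o(\eta)$. Both bounds follow. ∎

**Proof of Theorem 2.** Put $T=1/(8\sigma)$, and put $\vartheta=\frac12$ in case (b).

Apply Proposition 7 with $X_0=\Psi$, $c=c^*$ and $Y=0$. Since $\mathcal M(\mathrm{id},c^*)=0$, (3.5) gives $\varrho\le C\|\Psi-\mathrm{id}\|_{C^{1,\beta}}$. So $X(t)-\mathrm{id}$ for $t\le T$, and $\eta(\Gamma_T)$, are as small as we wish.

Now suppose that $X(t_0)$ is close to the identity in $C^{1,\alpha}$ and that $\eta(t_0)$ is small. Restart with $X_0=X(t_0)$ and the minimizing $c$. Then $\mathcal M(X_0,c)=(H-c)\,\theta\cdot N$, so $\varrho\le C\eta(t_0)$. The flow continues beyond $t_0+T$, and
$$\sup_{[t_0,t_0+T]}\|X-X(t_0)\|_{C^{1,\alpha}}+\sup_{[t_0+T/4,\,t_0+T]}\|H-c\|_{C^{1,\alpha}}\le C\eta(t_0).\tag{6.1}$$
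Successive parametrizations agree on overlaps, by part 1 of Proposition 7 applied with larger $\sigma$.

Write $\eta_j$ and $\mathcal E_j$ for the values at time $jT$. By the energy identity, there is $t'\in[jT+T/4,\ jT+3T/4]$ with $\|\nabla H(t')\|_{L^2}^2\le C(\mathcal E_j-\mathcal E_{j+1})$. By compactness, for every $\epsilon>0$,
$$\eta(t')\le\epsilon\min_c\|H(t')-c\|_{C^{1,\alpha}}+C_\epsilon\|\nabla H(t')\|_{L^2}.$$
Apply (6.1) at $t_0=jT$ and at $t_0=t'$, and take $\epsilon$ small. This gives
$$\eta_{j+1}^2\le\tfrac12\eta_j^2+C(\mathcal E_j-\mathcal E_{j+1}).\tag{6.2}$$

Suppose the smallness assumptions hold for $1\le j\le j_*$, and put $S_j=\sum_{i=j}^{j_*}\eta_i^2$. Summing (6.2) gives
$$\tfrac12S_j\le\eta_j^2+C(\mathcal E_j-\mathcal E_{j_*}).$$
By the lower bound in Lemma 9, the term $-C\mathcal E_{j_*}$ can be absorbed on the left. The upper bound then gives $S_j^{1-\vartheta}\le C\eta_j$. Since $\eta_j^2=S_j-S_{j+1}$, concavity yields
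$$\eta_j\le C\big(S_j^\vartheta-S_{j+1}^\vartheta\big),\qquad\text{hence}\qquad\sum_{j=1}^{j_*}\eta_j\le C\eta_1^{\vartheta/(1-\vartheta)}.$$

This bound is independent of $j_*$. By (6.1), the smallness assumptions therefore persist for all $j$ if $\Psi$ is close enough to the identity. So the flow is global, stays close to $\Gamma$, and converges in $C^{1,\alpha}$.

Since $\eta_j\to0$, the limit is stationary, and Lemma 9 identifies it as claimed. In case (b), letting $j_*\to\infty$ gives $S_j\le C(S_j-S_{j+1})$. Hence $S_j$ decays geometrically, and (6.1) gives exponential convergence. ∎
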